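# Metallic ferromagnetism in the Hubbard model at finite interaction strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$ we construct Hubbard models with finite-range hopping, finite band gap and finite on-site repulsion whose ground states are fully polarized Fermi seas of a single, partially filled, dispersive band. The result is uniform in the volume, holds on an interval of densities, and is stable under small changes of the hopping. The main tool is an operator inequality: the kinetic energy gained by depolarizing a Fermi sea is bounded by a constant times a frustration-free exchange energy.

## 1. Introduction

### Previous results

The Hubbard model was introduced to explain how spin-independent repulsion makes a metal ferromagnetic. Proving that it does so is a long-standing problem [1, §8]. The best results known to us are the following.

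* Nagaoka's theorem [2] treats one hole at $U=\infty$. Its extension to finite $U$ with additional interactions [3] also treats one hole.
* Flat-band ferromagnetism [4] holds at finite $U$, but for a dispersionless band.
* Tasaki [5] allowed finite $U$ and dispersive bands. The polarized band is then completely filled, so the state is an insulator.
* Tanaka and Tasaki [6] proved metallic ferromagnetism in any dimension, in the limit where both $U$ and the band gap are infinite. In the same limit they treated a model with a single active band [7], but only for a vanishing density of holes.
* Li, Lieb and Wu [8] covered a range of densities in multi-orbital models with Hund coupling and infinite intra-orbital repulsion.

We obtain a ferromagnetic metal in $d\ge2$ with all parameters finite, a single active band, and positive densities of both electrons and holes in that band.

### Results

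Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, let $|x|$ be the periodic sup norm, and put $\langle x\rangle=1+|x|$. A real function $\varepsilon$ on $\mathbb T^d$ is identified with a Fourier multiplier on $\ell^2(\Lambda)$, and $E_N$ is the sum of its $N$ lowest eigenvalues. We call $\varepsilon$ *Morse* if it is smooth and its critical points are nondegenerate. An example is $-2\sum_j\cos k_j$.

The space of *polarized Fermi seas* is spanned by the spin rotations of the Slater determinants in which $N$ up-spin electrons occupy $N$ lowest one-particle levels.

Given $\ell$, put $n_\ell=(2\ell+1)^d$ and $O=\{(r,\pm):r\in\mathbb Z^d,\ |r|\le\ell\}\setminus\{(0,-)\}$. By the parallelogram law,
$$(Wf)(x,r,\pm)=\frac{f(x)\pm f(x+r)}{2\sqrt{n_\ell}}$$
defines an isometry $\ell^2(\Lambda)\to\ell^2(\Lambda\times O)$. This decoration is in the spirit of [6, 7]. Our Hubbard model is
$$H=\sum_{z,z',\sigma}\mathfrak t_{zz'}c^*_{z\sigma}c_{z'\sigma}+U\sum_z n_{z\uparrow}n_{z\downarrow},\qquad \mathfrak t=W\varepsilon W^*+(\max\varepsilon+\Delta)(1-WW^*).$$
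Its lowest band is $\varepsilon$. If $\varepsilon$ is a trigonometric polynomial, $\mathfrak t$ has finite range.

**Theorem 1.** *Let $d\ge2$ and $0<\rho_0<1$, and let $\varepsilon$ be a Morse trigonometric polynomial. There are finite $\ell,\ell_0,L_0,U_0$ with the following property. If $U,\Delta\ge U_0$, if $L\ge L_0$ is a multiple of $\ell_0$, and if $\rho_0L^d\le N\le L^d$, then the $N$-electron ground states of $H$ are exactly the polarized Fermi seas. In particular they have total spin $N/2$.*

*The conclusion persists, with the perturbed lowest band, if one adds to $\mathfrak t$ any sufficiently small translation-invariant Hermitian hopping of a given finite range. The required smallness does not depend on $L$, $N$ or $U$.*

For densities in $(\rho_0,1)$ these states are metals. The momentum distribution jumps from $1$ to $0$ at the Fermi surface, and the charge gap $E_{N+1}+E_{N-1}-2E_N$ is $O(1/L)$. The number of orbitals is large and we do not estimate it. The theorem does not cover the one-orbital Hubbard model or the particular lattices of [7].

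To state the underlying inequality, write $|A|^2=A^*A$ and
$$c_\sigma(f)=\sum_x\overline{f(x)}c_{x\sigma},\qquad d\Gamma_\sigma(G)=\sum_{x,y}G_{xy}c^*_{x\sigma}c_{y\sigma},\qquad d\Gamma=d\Gamma_\uparrow+d\Gamma_\downarrow .$$
With traces taken without spin, define
$$\mathcal H(G)=\operatorname{Tr}G-d\Gamma(G).$$
For Hermitian $G$ we have $\|\mathcal H(G)\|\le\|G\|_1$. If $G\ge0$, the Pauli principle gives $\mathcal H(G)\ge0$ on states of maximal spin.

The singlet annihilator $s(f,g)=c_\uparrow(f)c_\downarrow(g)-c_\downarrow(f)c_\uparrow(g)$ is symmetric in $f,g$. For $s_{xy}=s(\delta_x,\delta_y)$ we have $|s_{xx}|^2=4n_{x\uparrow}n_{x\downarrow}$, and $|s_{xy}|^2=\frac12n_xn_y-2\mathbf S_x\cdot\mathbf S_y$ if $x\ne y$. Put
$$\mathcal S^{\le\ell}=\sum_{|x-y|\le\ell}|s_{xy}|^2,\qquad \mathcal S_n=\sum_{x,y}\langle x-y\rangle^{-n}|s_{xy}|^2 .$$
The kernel of $\mathcal S_n$ consists of the states of maximal spin; see (2) below.

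**Theorem 2.** *Let $d\ge2$ and $0<\rho_0<1$, and let $\varepsilon$ be Morse. There are $\ell,\ell_0,L_0$ and $J,c>0$ such that the following holds for $L,N$ as in Theorem 1. If $\mu$ is the $N$-th lowest eigenvalue of $\varepsilon$, then on the whole Fock space*
$$\mathcal H\big((\mu-\varepsilon)_+\big)+J\mathcal S^{\le\ell}\ge c\,\mathcal S_{d+3}.\tag{1}$$
*The same constants work in a $C^n$-neighbourhood of $\varepsilon$, for some $n=n(d)$.*

On $N$-electron states, $d\Gamma(\varepsilon)-E_N\ge\mathcal H((\mu-\varepsilon)_+)$. So the ground states of the one-band exchange model $d\Gamma(\varepsilon)+J\mathcal S^{\le\ell}$ are also exactly the polarized Fermi seas.

### Method

One step, the passage from local terms to all pairs of sites, is in the spirit of the scheme by which Stubbs, Ragone, MacDonald and Lin [9] classified the ground states of flat-band twisted bilayer graphene. There, frustration-freeness gives local annihilation relations. Operator identities propagate these to all pairs of sites, and highest-weight theory then identifies the ferromagnetic multiplet.

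Our Hamiltonian is not frustration-free. We prove quantitative bounds, in boxes of every size, for a frustration-free comparison operator $K$. We then decompose the kinetic energy dyadically around the Fermi surface. The main new estimate, Proposition 5, makes the sum over scales converge.

## 2. The comparison operator

In §§2–4 each cell $X\in\Lambda$ carries a localized spin $\frac12$ and $\nu$ electron orbitals. The cell of an orbital $x$ is $[x]$. In §5 the localized spins will be built from the Fermi sea itself.

Let $P_{XY}$ exchange two localized spins, and put $q_{XY}=(1-P_{XY})/2$, with $q_{XX}=0$. Define
$$s_{Xy}=\langle\uparrow|_Xc_{y\downarrow}-\langle\downarrow|_Xc_{y\uparrow},\qquad p_{Xy}=|s_{Xy}|^2=\tfrac12n_y-2\mathbf S_X\cdot\mathbf S_y,$$
$$K=\sum_{\langle XY\rangle}q_{XY}+\sum_xp_{[x]x},$$
where the first sum runs over nearest-neighbour bonds.

For a box $B$, let $K_B\le K$ be the sum of the terms inside $B$. Let $\mathcal N_B$ count the localized spins and the electrons in $B$, and let $S_B$ be their total spin quantum number. Put $m_B=\mathcal N_B/2-S_B$, and let $Q_B$ project onto $\{m_B\ge1\}$. Expanding the Casimir operator gives
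$$m_B\big(\tfrac12\mathcal N_B+S_B+1\big)=\sum_{X,Y\in B}q_{XY}+\sum_{X,y\in B}p_{Xy}+\tfrac12\sum_{x,y\in B}|s_{xy}|^2.\tag{2}$$
The same identity holds without localized spins. It shows that $K_B=Q_BK_B$, and that $Q_B\le Q_{B'}$ when $B\subset B'$.

**Lemma 3.** *(a) If all sides of $B$ lie in $[R/2,R]$, then*
$$\sum_{X,Y\in B}q_{XY}\le CR^{d+2}K_B,\qquad Q_B\le m_B\le CR^2K_B.$$
*(b) The sum of all $q_{XY}$, $p_{Xy}$ and $|s_{xy}|^2$ whose two cells differ by a given vector $Z$ is at most $C\langle Z\rangle^2K$.*

For the Heisenberg model, a bound like (a) appears in [10].

*Proof.* Join $X$ to $Y$ by a path of length $n$, and let $[x]=X$ and $[y]=Y$. Then
$$q_{XY}\le4n\sum_{e\in\text{path}}q_e,\qquad p_{Xy}\le2p_{Yy}+16q_{XY},\qquad |s_{xy}|^2\le4p_{Xx}+4p_{Xy}.$$
The first bound follows by telescoping, because $P_{XY}$ is a product of exchanges along the path, each used at most twice. The second follows from $p_{Xy}=P_{XY}p_{Yy}P_{XY}$ and $\|p_{Yy}\|=2$. The third follows from the identity $\langle\sigma|_Xs_{xy}=c_{x\sigma}s_{Xy}+c_{y\sigma}s_{Xx}$.

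Use paths that adjust one coordinate at a time. Summing over translates gives (b). Within $B$, the paths have length $O(R)$ and each bond lies on $O(R^{d+1})$ of them. So the right side of (2) is at most $CR^{d+2}K_B$. The left side is at least $m_B|B|/2$. ∎

We also need to know that partial transposition almost preserves positivity when the entries almost commute.

**Lemma 4.** *Let $A=(A_{ij})\ge0$ be a $D\times D$ matrix of operators on a finite-dimensional Hilbert space. Suppose that $\|[A_{ij},A_{kl}]\|\le\kappa$ for all indices. Then $A^t=(A_{ji})$ satisfies $A^t\ge-(D^3\kappa)^{1/2}$.*

*Proof.* For $\lambda>0$ let $T=(A+\lambda)^{-1}$. From $[1\otimes A_{mi},T]=-T[1\otimes A_{mi},A]T$ we get $\|[A_{mi},T_{jm}]\|\le D\kappa/\lambda^2$. Moreover
$$\big((A^t+\lambda)T^t\big)_{ij}=\delta_{ij}+\sum_m[A_{mi},T_{jm}].$$
Hence $\|(A^t+\lambda)T^t-1\|\le D^3\kappa/\lambda^2$. The Hermitian operator $A^t+\lambda$ is therefore invertible for every $\lambda>(D^3\kappa)^{1/2}$. ∎

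## 3. The estimate at one scale

Fix $a=1/(100d^2)$ and $\eta=a/4$. Let $h$ be a translation-invariant operator on the orbitals, with a smooth Hermitian $\nu\times\nu$ symbol satisfying
$$\big|\{k\in\mathbb T^d:\operatorname{dist}(0,\operatorname{spec}h(k))\le t\}\big|\le C_0t^{1-\eta}\qquad(t>0).\tag{3}$$
In §§3–4, constants depend only on $d,\nu,C_0$ and bounds on finitely many derivatives of the symbol.

If $\varepsilon$ is Morse, then $h=\varepsilon-\mu$ satisfies (3), uniformly in $\mu$ and under small $C^3$ perturbations. Away from critical points the measure is $O(t)$. Near one, the Morse lemma reduces the claim to a nondegenerate quadratic form in at least two variables, which gives $O(t\log(2+1/t))$.

Write $\Pi_\delta=1_{[-\delta,\delta]}(h)$.

**Proposition 5.** *Let $B$ be a cube of side $R\le L$. If $\delta\le6R^{-1+\eta}$ and $0\le G\le1_B\Pi_\delta1_B$, then*
$$\mathcal H(G)\ge-CR^{1-2\eta}K_B .$$

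*Proof.* For bounded $R$, use $\mathcal H(G)\ge-(\operatorname{Tr}G)Q_B$ and Lemma 3. So let $R$ be large.

Both sides commute with the electron number and the spin rotations of $B$. It therefore suffices to test on a unit highest-weight vector $\psi$ of the system in $B$, with definite electron number. Such a vector has exactly $m=m_B$ down spins, counting electrons and localized spins together. Writing $\langle\cdot\rangle$ for its expectation, put
$$\theta=R^{2-d}\langle K_B\rangle,\qquad\kappa=R^{d-1+2\eta}.$$
Lemma 3 gives $m\le CR^d\theta$. We must prove
$$\langle\mathcal H(G)\rangle\ge-CR^{-a}\kappa\theta.\tag{4}$$

Write $G=\sum_\alpha|\varphi_\alpha\rangle\langle\varphi_\alpha|$. For a family of vectors $u=(u_x)_{x\in B}$, define the seminorm
$$\|u\|_G^2=\sum_{x,y}G_{xy}\langle u_x,u_y\rangle=\sum_\alpha\Big\|\sum_x\overline{\varphi_\alpha(x)}u_x\Big\|^2 .$$

**Step 1: finite-range majorants.** For each integer $1\le r\le R$ there is $F_r\ge0$, of range less than $r$, such that
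$$\Pi_\delta\le CF_r,\qquad (F_r)_{xx}\le CR^{2\eta}/r.\tag{5}$$

To construct it, let $\Omega$ be the set of lattice momenta with $\operatorname{dist}(0,\operatorname{spec}h(k))\le\delta+C/r$. By (3) and Lipschitz continuity,
$$|\Omega|/L^d\le C(\delta+1/r)^{1-\eta}\le CR^{2\eta}/r.$$
The Fejér kernel $\Phi(k)=(rL)^{-d}\big|\sum_{X\in\{1,\dots,r\}^d}e^{ikX}\big|^2$ has total mass one on the lattice momenta, and mass bounded below on $|k|\le\pi/r$. The multiplier $F_r=\Phi*1_\Omega$ has the required properties.

Taking $r=R$ shows that for every set of cells $T\subset B$,
$$\operatorname{Tr}(1_TG)\le C\kappa|T|/R^d.\tag{6}$$

**Step 2: aligning electrons with block spins.** Repeatedly halve the sides of $B$, as evenly as possible, until single cells are reached. The blocks of level $j$ have sides in $[r_j/2,r_j]$, where $r_j=\lceil2^{-j}R\rceil$.

Define a $2\times2$ operator matrix by $(M_Y)_{\sigma\tau}=|\tau\rangle\langle\sigma|_Y$, and let $M_i$ be its average over a block $B_i$. For $x$ in the level-$j$ block $B_i$, put $c^j_{x\sigma}=\sum_\tau(M_i)_{\sigma\tau}c_{x\tau}$. We claim that for all $T\subset B$,
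$$\|1_T(c_{\cdot\sigma}-c^j_{\cdot\sigma})\psi\|_G^2\le CR^{2\eta}r_j\langle K_B\rangle=C\frac{r_j}{R}\kappa\theta.\tag{7}$$

Direct computation gives
$$\Big|c_{x\sigma}-\sum_\tau(M_Y)_{\sigma\tau}c_{x\tau}\Big|^2=p_{Yx}.\tag{8}$$
Since $G\le1$, this proves (7) at the level of single cells.

Now let $B_i$ be a block of scale $r$, with parent $B'$ and parent average $M'$. By (8) and (2), for $x\in B_i$ the operator $\sum_\tau(M_i-M')_{\sigma\tau}c_{x\tau}$ annihilates $\ker Q_{B'}$. Its value on $\psi$ is therefore $\sum_\tau c_{x\tau}\xi_{i\tau}$, where
$$\xi_{i\tau}=(M_i-M')_{\sigma\tau}Q_{B'}\psi .$$
Write $M_i-M'=\sum_Xt_XM_X$, with $\sum t_X=0$ and $|t_X|\le Cr^{-d}$. Then
$$\sum_{\sigma,\tau}|(M_i-M')_{\sigma\tau}|^2=\sum_Xt_X^2-2\sum_{X,Y}t_Xt_Yq_{XY}.$$
Both bounds of Lemma 3(a) now give $\|\xi_{i\tau}\|^2\le Cr^{2-d}\langle K_{B'}\rangle$.

Each block is coupled by $F_r$ to boundedly many others. By (5) and Cauchy–Schwarz, the increment between two consecutive levels, restricted to $T$, has squared $G$-seminorm at most
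$$C\sum_{i,\tau}\operatorname{Tr}(1_{B_i}F_r)\|\xi_{i\tau}\|^2\le CR^{2\eta}r\langle K_B\rangle .$$
Summing square roots over the levels proves (7).

**Step 3: the case $\theta\ge R^{-1/4}$.** Choose a level with $r=r_j\asymp R^{1/2}$, and abbreviate $1_i=1_{B_i}$. For $d_\sigma=\sum_x\overline{\varphi(x)}c^j_{x\sigma}$, the contributions of different blocks anticommute. Thus $\sum_\sigma\{d_\sigma^*,d_\sigma\}$ equals
$$\sum_i\Big(\|1_i\varphi\|^2\sum_{\sigma,\tau}(M_i)_{\sigma\tau}(M_i)_{\sigma\tau}^*+\sum_{\sigma,\tau,\tau'}\big[(M_i)_{\sigma\tau}^*,(M_i)_{\sigma\tau'}\big]c_\tau^*(1_i\varphi)c_{\tau'}(1_i\varphi)\Big).$$
The first inner sum is at most $1+|B_i|^{-1}$, and the commutators are $O(|B_i|^{-1})$. Hence $\sum_\sigma|d_\sigma|^2\le(1+Cr^{-d})\|\varphi\|^2$. Summing over $\varphi=\varphi_\alpha$ and using (6) and (7), we get
$$\langle d\Gamma(G)\rangle-\operatorname{Tr}G\le C\kappa\Big(r^{-d}+\sqrt{r\theta/R}+r\theta/R\Big)\le CR^{-1/8}\kappa\theta .$$
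This proves (4) in this case.

**Step 4: setup for $\theta<R^{-1/4}$.** We use two levels.

* Coarse blocks $B_I$ have side $\asymp R^{1-a}$. Their number is $D_0\asymp R^{da}$.
* Fine blocks $B_i$ have side $\asymp R^{1-4da}$. Their number is $D\asymp R^{1/25}$.

Let $I(i)$ label the coarse block containing $B_i$. Call an error *negligible* if it is $O(R^{-a}\kappa\theta)$.

Let $b_i$ and $z_i$ be the averages over $B_i$ of $S_X^+=|\uparrow\rangle\langle\downarrow|_X$ and $z_X=|\downarrow\rangle\langle\downarrow|_X$. Define $b_I$ likewise. Cauchy–Schwarz gives $|b_i|^2\le z_i$. The subspace with at most $m$ localized down spins contains $\psi$ and is invariant under all electron operators. On this subspace,
$$\|z_i\|,\ \|b_i\|^2\le CD\theta,\qquad\|b_I\|^2\le CD_0\theta.\tag{9}$$
Also $\sum_i|B_i|\,\|b_i\psi\|^2\le m$. With $\kappa_i=\operatorname{Tr}(1_iG)$, it follows that
$$\sum_i\|b_i\psi\|^2\le CD\theta,\qquad V:=\sum_i\kappa_i\|b_i\psi\|^2\le C\kappa\theta.\tag{10}$$

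For $x\in B_i$ put $u_x=c_{x\downarrow}\psi$ and $v_x=c_{x\uparrow}b_i\psi$. At the fine level, $c^j_{x\downarrow}\psi=v_x+c_{x\downarrow}z_i\psi$. Any family of the form $c_{x\sigma}\zeta_i$ ($x\in B_i$), restricted to any $T$, has $G$-seminorm at most
$$\sum_i\kappa_i^{1/2}\|\zeta_i\|\le C(D\kappa)^{1/2}\max_i\|\zeta_i\|.$$
Therefore (7) and (9) give
$$\|1_T(u-v)\|_G^2\le C\kappa\theta(R^{-4da}+D^3\theta)\le CR^{-4da}\kappa\theta,\qquad\|1_Tu\|_G^2\le CD^2\kappa\theta.\tag{11}$$

Finally put $\chi_\alpha=c^*_\uparrow(\varphi_\alpha)\psi$ and $Z=\sum_\alpha\|\chi_\alpha\|^2$. Then
$$\langle\mathcal H(G)\rangle=Z-\|u\|_G^2.$$
We show that $\|u\|_G^2\le V\le Z$ up to negligible errors.

**Step 5: upper bound on down-spin electrons.** The operator matrix
$$A_{ii'}=\sum_\alpha c_\uparrow(1_i\varphi_\alpha)c^*_\uparrow(1_{i'}\varphi_\alpha)$$
is positive, and $d\Gamma_\uparrow(1_iG1_{i'})=\kappa_i\delta_{ii'}-A_{i'i}$. The map $d\Gamma_\uparrow$ preserves commutators and is bounded by the trace norm. Since $G\le1$, commutators of entries of $A$ have norm at most $2\operatorname{Tr}G\le C\kappa$. Lemma 4 and (10) give
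$$\|v\|_G^2=\sum_{i,i'}\langle b_i\psi,d\Gamma_\uparrow(1_iG1_{i'})b_{i'}\psi\rangle\le V+CD^{5/2}\kappa^{1/2}\theta .$$
The error is negligible because $\kappa\ge R$ when $d\ge2$. By (10) and (11),
$$\|u\|_G^2\le V+CR^{-a}\kappa\theta.\tag{12}$$

**Step 6: lower bound on up-spin holes.** We may assume $Z\le\|u\|_G^2$, since otherwise (4) is immediate. Then $Z\le C\kappa\theta$. Use the trial vectors $\xi_\alpha=-\sum_Ic_\downarrow^*(1_I\varphi_\alpha)b_I\psi$ in
$$Z\ge2\operatorname{Re}\sum_\alpha\langle\chi_\alpha,\xi_\alpha\rangle-\sum_\alpha\|\xi_\alpha\|^2.\tag{13}$$

The anticommutation relations give
$$\sum_\alpha\|\xi_\alpha\|^2=\sum_i\kappa_i\|b_{I(i)}\psi\|^2-\sum_{\alpha,I,I'}\big\langle b_Ic_\downarrow(1_{I'}\varphi_\alpha)\psi,\ b_{I'}c_\downarrow(1_I\varphi_\alpha)\psi\big\rangle .$$
By (9) and (11), the last sum is $O(D_0^3D^2\kappa\theta^2)$, which is negligible.

Next,
$$\sum_\alpha\langle\chi_\alpha,\xi_\alpha\rangle=\sum_{\alpha,I}\big\langle c_\downarrow(1_I\varphi_\alpha)\psi,\ c_\uparrow(\varphi_\alpha)b_I\psi\big\rangle .$$
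Replacing $u$ by $v$ in the first argument costs at most
$$\sum_I\|1_I(u-v)\|_G(\operatorname{Tr}G)^{1/2}\|b_I\psi\|\le CD_0^{3/2}R^{-2da}\kappa\theta\le CR^{-da/2}\kappa\theta,$$
which is negligible. After this replacement and one anticommutation, the sum becomes
$$\sum_i\kappa_i\langle b_i\psi,b_{I(i)}\psi\rangle-\sum_{\alpha,i}\big\langle b_i\chi_\alpha,\ c^*_\uparrow(1_i\varphi_\alpha)b_{I(i)}\psi\big\rangle .$$
By (9), the last sum is bounded by $CD\theta\,Z^{1/2}(D\kappa)^{1/2}\le CD^{3/2}\theta^{1/2}\kappa\theta$. This too is negligible. So (13) yields
$$Z\ge V-\sum_i\kappa_i\|(b_i-b_{I(i)})\psi\|^2-CR^{-a}\kappa\theta.\tag{14}$$

It remains to bound the middle term. For $X\ne Y$,
$$S_X^-S_Y^++S_Y^-S_X^+=-2q_{XY}+z_X+z_Y-2z_Xz_Y.$$
Hence for real $t_X$ with sum zero,
$$\Big|\sum_Xt_XS_X^+\Big|^2=-\sum_{X\ne Y}t_Xt_Y(q_{XY}+z_Xz_Y).$$
Take $t=1_i/|B_i|-1_I/|B_I|$ with $I=I(i)$. Dropping nonpositive terms gives
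$$|b_i-b_I|^2\le\frac2{|B_i||B_I|}\sum_{X\in B_i,\,Y\in B_I}(q_{XY}+z_Xz_Y).$$
By (6), Lemma 3(a) and $m\le CR^d\theta$, the sum in (14) is at most
$$\frac{C\kappa}{R^d}\sum_I\frac1{|B_I|}\sum_{X,Y\in B_I}\langle q_{XY}+z_Xz_Y\rangle\le C\kappa\theta(R^{-2a}+D_0\theta).$$
This is negligible, so (12) and (14) prove (4). ∎

## 4. Summing over scales

Choose a real $g\in C_c^\infty((\frac14,1))$ with $\sum_{\lambda\in2^{\mathbb Z}}g(t/\lambda)^2=1$ for $t>0$. Put $f(t)=|t|^{1/2}g(-t)$. For dyadic $\delta\le1$, define
$$w_\delta(t)=\sum_{\lambda\in2^{\mathbb Z},\ \lambda\le\delta}\lambda f(t/\lambda)^2 .$$
Then $0\le w_\delta\le\delta1_{[-\delta,0]}$, and the sum over all dyadic $\lambda$ equals $(-t)_+$.

**Proposition 6.** *Under (3), $\mathcal H(w_\delta(h))\ge-C(\delta^\eta+L^{-\eta})K$.*

*Proof.* For dyadic $\lambda\le\delta$ put $R=\lceil\lambda^{-1/(1-\eta)}\rceil$, so that $R^{-1+\eta}\le\lambda\le2R^{-1+\eta}$.

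First suppose $3R\le L$. Take concentric cubes $B_n$ of side $3^nR$, for $n\ge0$, as long as they fit in the torus. End the sequence with the whole torus. Put
$$G=f(h/\lambda)1_{B_0}f(h/\lambda)\le\Pi_\lambda,\qquad G_n=1_{B_n}G1_{B_n}.$$

Fourier inversion of $f$ and Duhamel's formula show that derivatives of order $j$ of $f(h(k)/\lambda)$ are $O(\lambda^{-j})$. Integration by parts and periodization then give
$$|f(h/\lambda)_{xy}|\le C_j\big(1+\lambda|[x]-[y]|\big)^{-j}.$$
For distances $t\ge R$ we have $\lambda t\ge t^\eta$. Choosing $j=j(d)$ large, we obtain
$$\|G-G_n\|_1\le C(3^nR)^{-d-3}\qquad(n\ge1).$$

Write $Q_n=Q_{B_n}$. It commutes with $\mathcal H(G_j)$ for $j\le n$. The projection $Q_n-Q_{n-1}$ has range in $\ker Q_{n-1}$, where $\mathcal H(G_{n-1})\ge0$. Hence
$$Q_n\mathcal H(G_n)\ge Q_{n-1}\mathcal H(G_{n-1})-\|G_n-G_{n-1}\|_1Q_n .$$
Start from $\mathcal H(G)\ge Q_\Lambda\mathcal H(G)$ and iterate down to $n=1$. Proposition 5 on $B_1$ and Lemma 3(a) give
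$$\mathcal H(G)\ge-CR^{1-2\eta}K_{B_1}-C\sum_{n\ge2}(3^nR)^{-d-1}K_{B_n}.$$

Now sum over all translates. Those of $G$ add up to $R^df(h/\lambda)^2$, and those of $K_{B_n}$ add up to at most $|B_n|K$. Therefore
$$\lambda\,\mathcal H\big(f(h/\lambda)^2\big)\ge-C\lambda R^{1-2\eta}K\ge-C\lambda^\eta K .$$
These bounds sum to $-C\delta^\eta K$.

The remaining scales add up to $w_{\lambda_*}(h)$ for some $\lambda_*\le6L^{-1+\eta}$. Apply Proposition 5 to $w_{\lambda_*}(h)/\lambda_*$, with $B$ the whole torus. This contributes $-CL^{-\eta}K$. ∎

This already settles the analogous question for the ferromagnetic Kondo–Heisenberg lattice.

**Corollary 7.** *Let $d\ge2$ and $\nu=1$, and let $\varepsilon$ be Morse. There is $J_0$, independent of $L$, such that for $J\ge J_0$ and every electron number $1\le N\le L^d$, all ground states of $d\Gamma(\varepsilon)+JK$ have maximal total spin.*

*Proof.* Let $\mu$ be the $N$-th level, and rescale $h=\varepsilon-\mu$ so that $\|h\|\le\frac12$. Then $w_1(h)=(-h)_+$. Proposition 6 gives $d\Gamma(\varepsilon)+JK\ge E_N+(J-C)K$. The energy $E_N$ is attained, and $\ker K$ consists of the states of maximal spin. ∎

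## 5. Proof of Theorem 2

Now there are only electrons on $\Lambda$. Put $h=\varepsilon-\mu$ and $w=(-h)_+$.

**Localized orbitals inside the Fermi sea.** By (3), there is $\gamma>0$ such that $\mu\ge\min\varepsilon+4\gamma$ for all large $L$ and all $N\ge\rho_0L^d$. Fix a ball $\mathcal O\subset\mathbb T^d$ on which $\varepsilon\le\min\varepsilon+\gamma$. Then $\mu-\varepsilon\ge2\gamma$ on $\mathcal O$, also after a small perturbation of $\varepsilon$.

Choose smooth real functions with $\vartheta^2+\tilde\vartheta^2=1$, where $\vartheta$ is supported in $\mathcal O$ and equals $1$ on a smaller ball $\mathcal O'$. For $\ell_0$ large, the translates of $\mathcal O'$ by $(2\pi/\ell_0)\mathbb Z^d$ cover $\mathbb T^d$. So there is a real $\hat e\in C_c^\infty(\mathcal O')$ with
$$\sum_{n\in(\mathbb Z/\ell_0\mathbb Z)^d}\hat e(k+2\pi n/\ell_0)^2=\ell_0^d.$$
The functions
$$e_X(x)=L^{-d}\sum_k\hat e(k)e^{ik(x-\ell_0X)},\qquad X\in\big(\mathbb Z/(L/\ell_0)\mathbb Z\big)^d,$$
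are then orthonormal, and decay rapidly away from $\ell_0X$.

Let $P$ project onto their span. Put $g_x=(1-P)\delta_x$ and $n_X=d\Gamma(|e_X\rangle\langle e_X|)$. Group the sites into cells $\ell_0X+\{0,\dots,\ell_0-1\}^d$, so that $\nu=\ell_0^d$. The matrix symbol of $h$ for these cells is smooth and satisfies (3). Define
$$\tilde K=\sum_X(n_X-1)^2+\sum_{\langle XY\rangle}|s(e_X,e_Y)|^2+\sum_x|s(e_{[x]},g_x)|^2 .$$

**Lemma 8.** *For dyadic $\delta\le\min(\gamma,1)$, with $C$ independent of $\delta$,*
$$\mathcal H(w_\delta(h))\ge-C(\delta^\eta+L^{-\eta})\tilde K,\qquad\mathcal S_{d+3}\le C\tilde K .$$

*Proof.* We map each state $\omega$ to a mixed state $\omega'$ of the system of §2.

First embed the one-particle space in $\operatorname{ran}P\oplus\ell^2(\Lambda)$ by $\varphi\mapsto(P\varphi,(1-P)\varphi)$. The second summand supplies the electron orbitals. On the embedded Fock space, their annihilators act as $c_\sigma(g_x)$.

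Next measure each $n_X$. If $n_X=1$, keep the spin of that electron as the localized spin at $X$. Otherwise put a maximally mixed spin at $X$. This does not change the reduced state of the second summand. Since $w_\delta(h)P=0$, we have
$$\omega'\big(\mathcal H(w_\delta(h))\big)=\omega\big(\mathcal H(w_\delta(h))\big),\qquad\omega'(|s_{xy}|^2)=\omega(|s(g_x,g_y)|^2).$$

The other squared singlet operators are bounded and commute with every $n_X$. When the orbitals $e_X$ involved are singly occupied, they reduce to $2q_{XY}$ and $p_{Xy}$. Hence
$$\big|\omega(|s(e_X,e_Y)|^2)-2\omega'(q_{XY})\big|\le C\omega\big((n_X-1)^2+(n_Y-1)^2\big),$$
$$\big|\omega(|s(e_X,g_y)|^2)-\omega'(p_{Xy})\big|\le C\omega\big((n_X-1)^2\big).$$
In particular $\omega'(K)\le C\omega(\tilde K)$. Proposition 6 now gives the first claim.

For the second, insert $\delta_x=g_x+\sum_X\overline{e_X(x)}e_X$ in both arguments of $s_{xy}$. The coefficients decay rapidly. Cauchy–Schwarz, the comparisons above and Lemma 3(b) give
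$$\sum_x|s_{x,x+z}|^2\le C\langle z\rangle^2\tilde K.$$
Multiply by $\langle z\rangle^{-d-3}$ and sum over $z$. ∎

**The part away from the Fermi surface.** Call a family $(\varphi_z)$, indexed by sites, *localized* if $|\varphi_z(x)|\le C_n\langle x-z\rangle^{-n}$ for all $n$, uniformly in $L$ and $\mu$. Cauchy–Schwarz gives
$$|s(\varphi,\varphi')|^2\le\|\varphi\|_{\ell^1}\|\varphi'\|_{\ell^1}\sum_{x,y}|\varphi(x)||\varphi'(y)|\,|s_{xy}|^2.\tag{15}$$
So any two localized families satisfy $\sum_z|s(\varphi_z,\varphi_z')|^2\le C\mathcal S_{d+4}$. Since $(n_X-1)^2=1-n_X+\frac12|s(e_X,e_X)|^2$, it follows that
$$\tilde K\le\mathcal H(P)+C\mathcal S_{d+4}.\tag{16}$$

For $\varphi\ne0$ put $\tilde\varphi=\varphi/\|\varphi\|^{1/2}$. The one-orbital inequality $1-n_\uparrow-n_\downarrow\ge-n_\uparrow n_\downarrow$ reads
$$\mathcal H(|\varphi\rangle\langle\varphi|)\ge-\tfrac14|s(\tilde\varphi,\tilde\varphi)|^2 .$$
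As $|\tilde\varphi(x)|\le|\varphi(x)|^{1/2}$, the map $\varphi\mapsto\tilde\varphi$ preserves localization. Thus
$$\mathcal H(FF^*)\ge-C\mathcal S_{d+4}\quad\text{whenever the columns of }F\text{ form a localized family.}\tag{17}$$

We have $\vartheta P\vartheta=P$, and $w_\delta(h)$ vanishes on $\mathcal O$. Therefore
$$w-w_\delta(h)-\gamma P=\sum_{\lambda>\delta}\lambda\big(\tilde\vartheta f(h/\lambda)\big)^2+\big(\vartheta\sqrt{\mu-\varepsilon-\gamma}\big)^2+\gamma\,\vartheta(1-P)\vartheta .$$
For fixed $\delta$, the right side is a finite sum of operators covered by (17). Combining this with (16) and Lemma 8,
$$\mathcal H(w)\ge\big(\gamma-C\delta^\eta-CL^{-\eta}\big)\tilde K-C_\delta\mathcal S_{d+4}.$$

Fix $\delta$ small and $L_0$ large, so that the bracket is at least $\gamma/2$. By Lemma 8, there are $c,J>0$ with
$$\mathcal H(w)\ge2c\,\mathcal S_{d+3}-J\mathcal S_{d+4}.$$
Finally, $\mathcal S_{d+4}\le\mathcal S^{\le\ell}+\ell^{-1}\mathcal S_{d+3}$. Any $\ell\ge J/c$ gives (1).

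The constants used only (3), the bound $\mu-\varepsilon\ge2\gamma$ on $\mathcal O$, and decay estimates of finitely many orders depending on $d$. They are therefore uniform in a $C^n$-neighbourhood of $\varepsilon$. ∎

## 6. Proof of Theorem 1

Take $\ell,\ell_0,L_0,J,c$ from Theorem 2, enlarge $L_0$ beyond $2\ell+1$, and put $U_0=48n_\ell^2J+2$. We treat a perturbed hopping $\mathfrak t'$ directly. The case $\mathfrak t'=\mathfrak t$ is included.

The lowest band of $\mathfrak t$ is simple and isolated. Apply the perturbed spectral projection to its Bloch vector and normalize. This gives an isometry $W'$ onto the lowest band $\varepsilon'$ of $\mathfrak t'$. As the perturbation tends to zero, $\varepsilon'$ and the symbol of $W'$ converge to their unperturbed values in every $C^n$. So we may assume that Theorem 2 applies to $\varepsilon'$, and that the other bands lie above $\max\varepsilon'+\Delta-1$.

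Identify $\ell^2(\Lambda)$ with $\operatorname{ran}W'$, so that $\mathcal H$, $s$ and $\mathcal S$ refer to electrons in the lowest band. Let $N_+$ count the electrons in the other bands, and put $\mathcal D=\sum_zn_{z\uparrow}n_{z\downarrow}$. Define $\mu$ and $E_N$ using $\varepsilon'$. On $N$-electron states, (1) gives
$$H-E_N\ge c\,\mathcal S_{d+3}-J\mathcal S^{\le\ell}+(\Delta-1)N_++U\mathcal D.\tag{18}$$

It remains to control $\mathcal S^{\le\ell}$ by the on-site repulsion. Split $c_{z\sigma}=\alpha_{z\sigma}+\beta_{z\sigma}$ into its lowest-band part and the rest. Then
$$\alpha_{z\uparrow}\alpha_{z\downarrow}=c_{z\uparrow}c_{z\downarrow}+c_{z\downarrow}\beta_{z\uparrow}-\alpha_{z\uparrow}\beta_{z\downarrow}.$$
The left side is $\frac12s(f_z',f_z')$, where $f'_z=W'^*\delta_z$. Since $\sum_{z,\sigma}|\beta_{z\sigma}|^2=N_+$,
$$\sum_z|s(f_z',f_z')|^2\le12(\mathcal D+N_+).\tag{19}$$

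The unperturbed vectors $f_z=W^*\delta_z$ are $f_{x,r,\pm}=(\delta_x\pm\delta_{x+r})/(2\sqrt{n_\ell})$. With $f_{x,0,-}=0$, they satisfy
$$s_{x,x+r}=n_\ell\big(s(f_{x,r,+},f_{x,r,+})-s(f_{x,r,-},f_{x,r,-})\big).$$
Hence $\mathcal S^{\le\ell}\le2n_\ell^2\sum_z|s(f_z,f_z)|^2$.

By symmetry of $s$, we have $s(f_z',f_z')-s(f_z,f_z)=s(f_z'-f_z,f_z'+f_z)$. By (15), the squares of these differences sum to at most $o(1)\mathcal S_{d+3}$ as the perturbation tends to zero, uniformly in $L$. Together with (19), this gives
$$\mathcal S^{\le\ell}\le48n_\ell^2(\mathcal D+N_+)+o(1)\mathcal S_{d+3}.$$
Substituting in (18), for $U,\Delta\ge U_0$ and a sufficiently small perturbation,
$$H-E_N\ge\tfrac c2\,\mathcal S_{d+3}+N_+ .$$

Every polarized Fermi sea has energy $E_N$, and is therefore a ground state. Conversely, every ground state is annihilated by $N_+$ and by $\mathcal S_{d+3}$. It lies in the lowest band and has spin $N/2$. The highest-weight vectors of this sector contain only up-spin electrons, which do not interact. Those of energy $E_N$ are spanned by the Slater determinants filling $N$ lowest levels. ∎
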